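\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\def\pf{\noindent{\bf Proof.\quad}}
\newcommand{\qed}{\hfill$\Box$}

\begin{document}
\title{Blow-up rate for higher order semilinear heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study finite time blow-up for $u_t+(-\Delta)^m u=|u|^{p-1}u$, in $\R^n$ or in a bounded smooth domain under Dirichlet conditions. For every order $m$, and with no sign condition, we prove the type I estimate $\|u(t)\|_{L^\infty}\le C(T-t)^{-1/(p-1)}$. It holds for all $p>1$ if $n\le 2$, and for $p<\frac{n+2}{n-2}$ if $n\ge 3$. For radial solutions it holds in the whole Sobolev subcritical range $(n-2m)p<n+2m$.
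\end{abstract}

\section{Introduction}

This paper is concerned with semilinear parabolic equations of order $2m$. We ask whether a solution can blow up faster than the solutions of the associated ordinary differential equation.

Let $m,n\ge 1$ be integers, $p>1$ and $0<T<\infty$. Let $\Omega$ be either $\R^n$ or a bounded smooth domain in $\R^n$. We consider
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
u_t+(-\Delta)^m u=|u|^{p-1}u & \text{in } \Omega\times(0,T),\\[1mm]
u=\nabla u=\dots=\nabla^{m-1}u=0 & \text{on } \partial\Omega\times(0,T).
\end{array}\right.
\end{equation}
By a solution we mean a classical solution $u\in C^{2m,1}(\overline\Omega\times(0,T))$ that is bounded on $\Omega\times(0,T')$ for every $T'<T$. No decay at infinity is assumed. The equation is invariant under the scaling
\begin{equation}\label{scaling}
u(x,t)\ \longmapsto\ \rho^{\frac{2m}{p-1}}u(\rho x,\rho^{2m}t),\qquad \rho>0,
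\end{equation}
and the exponent $p$ is called Sobolev subcritical if $(n-2m)p<n+2m$.

\begin{definition}
A solution of (\ref{eq}) blows up at time $T$ if it is unbounded on $\Omega\times(0,T)$. The blow-up is of type I if there is $C>0$ such that
\begin{equation}\label{typeI}
\|u(t)\|_{L^\infty(\Omega)}\le C\,(T-t)^{-\frac1{p-1}},\qquad 0<t<T.
\end{equation}
Otherwise it is of type II.
\end{definition}

The rate in (\ref{typeI}) is that of $u'=u^p$, so it cannot be improved. A basic problem is to decide whether type II blow-up can occur for subcritical $p$.

For $m=1$ the answer is negative. Giga and Kohn \cite{GK1,GK2} found a monotone energy with a Gaussian weight. In $\R^n$ and in convex domains, they used it to prove (\ref{typeI}) for subcritical $p$ when $u\ge0$ or $(3n-4)p<3n+8$. These last restrictions were removed by Giga, Matsui and Sasayama \cite{GMS1,GMS2}. Quittner \cite{Q} obtained universal estimates for positive solutions from a Liouville theorem. Sign-changing solutions in non-convex domains were treated recently by Miura, Takahashi and Zhanpeisov \cite{MTZ}. At the Sobolev exponent type II blow-up can occur, see for instance Schweyer \cite{Sc}.

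For $m\ge2$ much less is known. Blow-up patterns have been studied by asymptotic and numerical methods by Galaktionov \cite{G1,G2} and by Budd, Galaktionov and Williams \cite{BGW}, who found nonconstant self-similar profiles already for $n=1$. For odd $m$, particular type I solutions were constructed by Ghoul, Nguyen and Zaag \cite{GNZ}. The main tools of the second order theory are missing. There is no maximum principle, and positivity is not preserved. Moreover, the operator $(-\Delta)^m+\frac1{2m}y\cdot\nabla$ that appears in similarity variables is not symmetric in a weighted $L^2$ space, and no analogue of the Giga--Kohn energy is known. To our knowledge, the estimate (\ref{typeI}) for general solutions of (\ref{eq}) has been open for every $m\ge2$, even for $u_t+u_{xxxx}=u^3$ on the line.

Our main result is the following.

\begin{theorem}\label{main}
Let $m\ge1$ and let $u$ be a solution of (\ref{eq}). Assume that one of the following holds:
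\begin{itemize}
\item[{\rm(i)}] $(n-2)p<n+2$;
\item[{\rm(ii)}] $n\ge2$, $(n-2m)p<n+2m$, and $\Omega$ and $u$ are radially symmetric about the origin.
\end{itemize}
Then (\ref{typeI}) holds. If $t_0\in(0,T)$ and $|u|\le M$ on $\Omega\times(0,t_0]$, then the constant $C$ depends only on $m,n,p,\Omega,T,t_0$ and $M$.
\end{theorem}

\begin{remark}
Condition (i) is void for $n\le2$. Thus Theorem \ref{main} settles the problem for every $m$ in dimensions one and two, and for radial solutions in all dimensions. For $m=1$ it gives a short proof of the known subcritical estimate. It does not cover nonradial solutions when $m\ge2$, $n\ge3$ and $p$ is subcritical with $p\ge\frac{n+2}{n-2}$. We do not know whether (\ref{typeI}) holds in that range.
\end{remark}

In place of an exact Lyapunov functional, we prove a monotonicity inequality with a bounded error term. The energy is localized by a weight whose width is a large multiple $\Lambda$ of the parabolic scale. Subcriticality produces a coercive term in the derivative of this energy, and the task is to show that this term dominates the flux of energy through the weight. For $m=1$ the flux is bounded by the energy and the dissipation, a property used systematically by Gallay and Slijep\v cevi\'c \cite{GS}. For $m\ge2$ it involves $\nabla^{2m-1}u$ and is superlinear in the energy. We estimate it on each time slice by elliptic theory, at a length scale determined by the energy itself, and we treat all centers of the weight at once.

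Two further steps adapt ideas from the second order theory. The lower bound for the energy comes from the principle that negative energy forces blow-up, as in Levine \cite{L} and \cite{GK2}. Letting the final time of the weight vary then gives Morrey bounds, as in Souplet \cite{So}.

In \S2 we define the weighted energy and derive an inequality for its derivative. In \S3 we estimate the flux. In \S4 we deduce the monotonicity inequality and the Morrey bounds, and prove Theorem \ref{main}.

Using (\ref{scaling}), we assume from now on that $T=1$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $m,n,p$ and $\Omega$. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ when both $A\lesssim B$ and $B\lesssim A$. Functions on $\Omega$ are extended by zero, $\nabla^k u$ is the full tensor of derivatives of order $k$, and $B_r=B_r(0)$.

\section{Derivation of the weighted energy inequality}

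In this section we introduce the weighted energy and compute its derivative. Put
\[
\gamma=\frac{p+1}{p-1},\qquad \alpha=2m\gamma,\qquad q=\frac{p+1}{2p}\in(0,1).
\]
Let $d=n$ in case (i) and $d=1$ in case (ii). In both cases
\begin{equation}\label{range}
\alpha>n\qquad\text{and}\qquad \alpha>md .
\end{equation}
We use the densities
\[
e(u)=\frac12|\nabla^m u|^2-\frac{|u|^{p+1}}{p+1},\qquad g(u)=|\nabla^m u|^2+|u|^{p+1}.
\]
The scaling (\ref{scaling}) multiplies them by $\rho^\alpha$, and it multiplies $u_t^2$ by $\rho^{\alpha+2m}$.

We call a domain $\Omega'$ {\it admissible} if it is a translate of $\lambda\Omega$ for some $\lambda\ge1$. The boundaries of admissible domains are uniformly smooth at unit scale, so local elliptic and parabolic estimates hold on them with uniform constants. In particular, the local $L^r$ and Schauder estimates of Solonnikov \cite{Sol} give the following standard fact.

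\begin{itemize}
\item[(P)] Let $\Omega'$ be admissible and let $v$ solve (\ref{eq}) in $\Omega'\times(t-\sigma,t]$, with $|v|\le N$. Then $v_t(\cdot,t)$ and $\nabla^jv(\cdot,t)$, $j\le 2m$, are bounded on $\Omega'$ by a constant depending only on $m,n,p,\Omega,\sigma$ and $N$.
\end{itemize}

We now define the weight. It is made constant near the origin, which matters only in case (ii). Fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,1]$, $\chi=1$ on $[2,\infty)$ and $|\chi'|\le2$. Set
\[
\delta=\min\Big\{1,\frac{\alpha-n}{16n}\Big\},\qquad \Theta(z)=\chi\Big(\frac{|z|}\delta\Big)z,\qquad \varphi(w)=(1+|w|^2)^{-n}.
\]
For $y\in\R^n$ and $L>0$, let
\[
\eta_{y,L}(x)=\varphi(w),\qquad w=\Theta\Big(\frac xL\Big)-\frac yL .
\]
Since $|\Theta(z)-z|\le2$ and $\Theta=0$ on $B_\delta$, we have
\begin{equation}\label{weight}
\eta_{y,L}(x)\approx\varphi\Big(\frac{x-y}L\Big),\qquad
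|\nabla^j\eta_{y,L}|\lesssim L^{-j}\,\eta_{y,L}\,{\bf 1}_{\{|x|\ge\delta L\}}\quad(1\le j\le m).
\end{equation}
In particular $\int_{\R^n}\eta_{y,L}\approx L^n$.

The function $\varrho(z)=z\cdot\nabla\Theta(z)-\Theta(z)$ is smooth and compactly supported, and $|\varrho|\le8\delta$. We have $L\partial_Lw=-w-\varrho(x/L)$, and hence
\[
L\partial_L\log\eta_{y,L}=2n\,\frac{w\cdot(w+\varrho(x/L))}{1+|w|^2}\ge-8n\delta\ge-\frac{\alpha-n}2 .
\]
Therefore the function $b=\frac1{2m}\big(\alpha-n+L\partial_L\log\eta_{y,L}\big)$ satisfies
\begin{equation}\label{b}
b\ge\frac{\alpha-n}{4m}>0,\qquad |\nabla^jb|\lesssim L^{-j}\quad(0\le j\le m).
\end{equation}

Fix $S\in(0,1]$ and $\Lambda\ge1$. For $0<t<S$ and $y\in\R^n$ write
\[
\tau=S-t,\qquad L=\Lambda\tau^{\frac1{2m}},\qquad \eta_y=\eta_{y,L},
\]
and define
\begin{align*}
\cE_y(t)&=\frac{\tau^\gamma}{L^n}\int_\Omega\eta_y\,e(u), &
\cG_y(t)&=\frac{\tau^\gamma}{L^n}\int_\Omega\eta_y\,g(u),\\
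\cD_y(t)&=\frac{\tau^{\gamma+1}}{L^n}\int_\Omega\eta_y\,u_t^2, &
\cF_y(t)&=\frac{\tau^\gamma}{L^n}\int_{\Omega\setminus B_{\delta L}}\eta_y\sum_{k=m}^{2m-1}\tau^{\frac{k-m}m}|\nabla^ku|^2 .
\end{align*}
These quantities are finite by (P), and $|\cE_y|\le\cG_y$. They are invariant under (\ref{scaling}) if $y$ and $S$ are rescaled as well, and so is $\tau\frac d{dt}\cE_y$. Thus, {\it to prove an estimate at one fixed time, we may assume that $\tau=1$ and $L=\Lambda$}, provided we replace $\Omega$ by the admissible domain $\tau^{-1/(2m)}\Omega$. This preserves radial symmetry. Note that by our convention the constants below do not depend on $u$, $S$ or $\Lambda$.

\begin{lemma}\label{energy}
For all $y\in\R^n$ and $0<t<S$,
\begin{align}
\cE_y&\ge c\,\cG_y-C\big(1+\cD_y^q\big),\label{coercive}\\
\tau\frac d{dt}\cE_y&\le-\frac12\cD_y-c\,\cG_y+C+C\Lambda^{-2}\cF_y .\label{derivative}
\end{align}
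\end{lemma}

\pf Assume $\tau=1$ and write $\eta=\eta_y$. The integrations by parts below are justified by the boundary conditions, by (P), and by the integrability of $\eta$ and its derivatives.

\smallskip
\noindent{\it Step} 1. Let $\psi$ be either $\eta$ or $b\eta$. We claim that
\begin{equation}\label{virial}
\Lambda^{-n}\int_\Omega\psi\,e(u)\ge c\,\cG_y-C\big(1+\cD_y^q\big).
\end{equation}
For $\psi=\eta$ this is (\ref{coercive}).

By (\ref{weight}), (\ref{b}) and $\Lambda\ge1$, we have $\psi\approx\eta$ and $|\nabla^j\psi|\lesssim\psi$ for $j\le m$. Multiplying (\ref{eq}) by $\psi u$ gives
\[
\int\psi uu_t+\int\psi|\nabla^mu|^2+I=\int\psi|u|^{p+1},\qquad
I=\int\big\langle\nabla^mu,\ \nabla^m(\psi u)-\psi\nabla^mu\big\rangle .
\]
This can be rewritten as
\begin{equation}\label{virial2}
\frac{p+3}2\int\psi\,e(u)=\frac{p-1}4\int\psi|\nabla^mu|^2+\frac{p-1}{2(p+1)}\int\psi|u|^{p+1}-\int\psi uu_t-I .
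\end{equation}
The extension of $u$ by zero lies in $H^m_{\rm loc}(\R^n)$, and $\psi$ is comparable to a constant on each unit cube. Summing the usual interpolation inequality over unit cubes, we get for every $\epsilon>0$
\[
|I|\le C\sum_{j<m}\int\psi|\nabla^mu||\nabla^ju|\le\epsilon\int\psi|\nabla^mu|^2+C_\epsilon\int\psi u^2 .
\]
Young's inequality gives
\[
C_\epsilon u^2+|uu_t|\le\epsilon|u|^{p+1}+C'_\epsilon\big(1+|u_t|^{2q}\big),
\]
and H\"older's inequality gives $\Lambda^{-n}\int\psi(1+|u_t|^{2q})\lesssim1+\cD_y^q$. Inserting these bounds in (\ref{virial2}) and fixing $\epsilon$ small, we obtain (\ref{virial}).

\smallskip
\noindent{\it Step} 2. With the weight frozen, we have
\begin{equation}\label{frozen}
\frac d{dt}\int\eta\,e(u)=\int u_t\Big[(-1)^m\sum_{i_1,\dots,i_m}\partial_{i_1\cdots i_m}\big(\eta\,\partial_{i_1\cdots i_m}u\big)-\eta|u|^{p-1}u\Big].
\end{equation}
To see this without differentiating $u_t$ in space, write
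\[
|\nabla^mu(t+h)|^2-|\nabla^mu(t)|^2=\big\langle\nabla^m(u(t+h)-u(t)),\ \nabla^m(u(t+h)+u(t))\big\rangle ,
\]
integrate by parts, divide by $h$, and let $h\to0$.

By (\ref{eq}) and Leibniz' rule, the right hand side of (\ref{frozen}) equals $-\int\eta u_t^2+\int u_tJ$, where
\[
|J|\lesssim\sum_{j=1}^m|\nabla^j\eta||\nabla^{2m-j}u|\lesssim\Lambda^{-1}\eta\,{\bf 1}_{\{|x|\ge\delta\Lambda\}}\sum_{k=m}^{2m-1}|\nabla^ku| .
\]
Next we account for the time dependence of the weight. We have $\tau^\gamma L^{-n}=\Lambda^{-n}\tau^{(\alpha-n)/(2m)}$ and $\tau\frac{dL}{dt}=-\frac L{2m}$, so that
\[
\tau\,\partial_t\big(\tau^\gamma L^{-n}\eta\big)=-b\,\tau^\gamma L^{-n}\eta .
\]
Hence, at $\tau=1$,
\begin{equation}\label{identity}
\frac d{dt}\cE_y=-\cD_y+\Lambda^{-n}\int u_tJ-\Lambda^{-n}\int b\eta\,e(u).
\end{equation}
The second term on the right is at most $\frac14\cD_y+C\Lambda^{-2}\cF_y$. By (\ref{virial}) and $q<1$, the third is at most $-c\,\cG_y+\frac14\cD_y+C$. This proves (\ref{derivative}). \qed

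\section{Energy flux Lemma}

In this section we estimate the term $\cF_y$ in (\ref{derivative}). Set
\[
\theta=\frac{2m-2}{\alpha-d}.
\]
The inequality $\alpha>md$ is equivalent to $d\theta<2$. It is also equivalent to $\theta<\frac{2m}\alpha=\frac{p-1}{p+1}$. Thus (\ref{range}) gives
\begin{equation}\label{exponents}
d\theta<2\qquad\text{and}\qquad q(1+\theta)<1 .
\end{equation}

\begin{lemma}\label{flux}
Let $K\ge1$ and $0<t<S$. Suppose that $\cE_z(t)\le K$ for every $z\in\R^n$. Then, at time $t$,
\begin{equation}\label{fluxest}
\cF_y\lesssim\Lambda^{d\theta}\big(K^{1+\theta}+\cD_y\big)\qquad\text{for every } y\in\R^n .
\end{equation}
\end{lemma}

\pf We regard (\ref{eq}) as an elliptic equation with right hand side $-u_t$. The starting point is an estimate that is linear in the energy, on balls where the energy is at most one.

\medskip
\noindent{\bf Claim 1}. {\it Let $\Omega'$ be admissible with $0\in\Omega'$. Let $v\in C^{2m}(\overline{\Omega'})$ satisfy the Dirichlet conditions and
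\[
(-\Delta)^mv=|v|^{p-1}v-f\quad\text{in }\Omega' .
\]
If $G:=\int_{B_3}g(v)\le1$, then}
\begin{equation}\label{claim1}
\sum_{k=m}^{2m}\int_{\Omega'\cap B_1}|\nabla^kv|^2\lesssim\int_{B_3}\big(g(v)+f^2\big).
\end{equation}

We first subtract a polynomial $P$ of degree less than $m$, so that $h=v-P$ satisfies
\begin{equation}\label{poincare}
\|h\|_{H^m(B_3)}\lesssim\|\nabla^mv\|_{L^2(B_3)}\le G^{\frac12}.
\end{equation}
If $B_2\subset\Omega'$, such a $P$ is given by Poincar\'e's inequality. Otherwise $B_2$ contains a point of $\partial\Omega'$, so $|B_3\setminus\Omega'|\ge c$. As $v,\dots,\nabla^{m-1}v$ vanish on this set, (\ref{poincare}) then holds with $P=0$, and we make this choice. In either case $\zeta h\in H^{2m}(\Omega')\cap H_0^m(\Omega')$ for every $\zeta\in C_0^\infty(B_2)$.

Since $G\le1$, we have
\[
\|P\|_{L^\infty(B_3)}\lesssim\|v\|_{L^{p+1}(B_3)}+\|h\|_{L^2(B_3)}\lesssim G^{\frac1{p+1}}.
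\]
Hence $|P|^p\lesssim G^{1/2}$ on $B_3$, and
\begin{equation}\label{heq}
|(-\Delta)^mh|\lesssim|h|^p+G^{\frac12}+|f|\qquad\text{in }\Omega'\cap B_3 .
\end{equation}

Let $Z\in H^{2m}(\Omega')\cap H^m_0(\Omega')$ be supported in $B_2$. With all norms taken on $\Omega'$, the estimate of Agmon, Douglis and Nirenberg \cite{ADN} reads
\begin{equation}\label{adn}
\|Z\|_{H^{2m}}\lesssim\|(-\Delta)^mZ\|_{L^2}+\|Z\|_{L^2}.
\end{equation}
We also have the interpolation inequalities
\begin{equation}\label{interp}
\|Z\|_{H^{2m-1}}\lesssim\|Z\|_{H^m}^{\frac1m}\|Z\|_{H^{2m}}^{1-\frac1m},\qquad
\|Z\|_{L^{2p}}^p\lesssim\|Z\|_{H^m}^{p-\vartheta}\|Z\|_{H^{2m}}^{\vartheta},
\end{equation}
with some $\vartheta\in[0,1)$. Indeed, $H^\sigma\subset L^{2p}$ for $\sigma=\frac{n(p-1)}{2p}$, and $\alpha>n$ means exactly that $\sigma<m+\frac mp$. So we may take $\vartheta=\frac pm\max\{\sigma-m,0\}$.

Put $\Phi(r)=\|h\|_{H^{2m}(\Omega'\cap B_r)}$ and $A=G^{1/2}+\|f\|_{L^2(B_3)}$. Let $1\le r<r'\le2$ and $a=r'-r$. Choose $\zeta_1,\zeta_2\in C_0^\infty(B_{r'})$ with $\zeta_1=1$ on $B_r$, $\zeta_2=1$ near the support of $\zeta_1$, and $|\nabla^j\zeta_i|\lesssim a^{-j}$ for $j\le2m$. By (\ref{heq}) and (\ref{adn}),
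\[
\Phi(r)\le\|\zeta_1h\|_{H^{2m}}\lesssim A+\|\zeta_2h\|_{L^{2p}}^p+a^{-2m}\|\zeta_2h\|_{H^{2m-1}} .
\]
Moreover $\|\zeta_2h\|_{H^m}\lesssim a^{-m}G^{1/2}$ and $\|\zeta_2h\|_{H^{2m}}\lesssim a^{-2m}\Phi(r')$. We apply (\ref{interp}) to $\zeta_2h$ and then Young's inequality. Because $G\le1$ and $\frac{p-\vartheta}{1-\vartheta}\ge1$, we obtain
\[
\Phi(r)\le\frac12\Phi(r')+\frac{CA}{(r'-r)^{\kappa}}
\]
with some $\kappa=\kappa(m,n,p)>0$. Since $\Phi$ is bounded on $[1,2]$, the iteration lemma \cite[Ch.~V, Lemma 3.1]{Gi} gives $\Phi(1)\lesssim A$. This proves (\ref{claim1}), as $\nabla^kh=\nabla^kv$ for $k\ge m$.

\medskip
For the rest of the proof we assume $\tau=1$ and write $H=\sum_{k=m}^{2m-1}|\nabla^ku|^2$.

\medskip
\noindent{\bf Claim 2}. {\it For $z\in\R^n$ let $U_z=\big(\Omega\cap B_\Lambda(z)\big)\setminus B_{\delta\Lambda}$. Then}
\begin{equation}\label{claim2}
\Lambda^{-n}\int_{U_z}H\lesssim\cD_z+\Lambda^{d\theta}(1+\cG_z)^{1+\theta}.
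\end{equation}

By (\ref{weight}) we have $\eta_z\approx1$ on $B_{5\Lambda}(z)$, so
\begin{equation}\label{ball}
\int_{B_{5\Lambda}(z)}g(u)\lesssim\Lambda^n\cG_z,\qquad\int_{B_{5\Lambda}(z)}u_t^2\lesssim\Lambda^n\cD_z .
\end{equation}
We first show that, for some $C_1\ge1$,
\begin{equation}\label{packing}
\int_{B_{3\ell}(x)}g(u)\le C_1\,\ell^{\,n-d}\Lambda^d\,\cG_z\qquad\text{for all } x\in U_z,\ 0<\ell\le1 .
\end{equation}
In case (i) we have $d=n$, and this is contained in (\ref{ball}).

In case (ii), consider the cap $\{x':|x'|=|x|,\ |x'-x|<\Lambda\}$. Since $|x|\ge\delta\Lambda$, its area is at least $c\Lambda^{n-1}$. A ball of radius $6\ell$ meets it in area at most $C\ell^{n-1}$. So a maximal $6\ell$-separated subset of the cap has at least $c(\Lambda/\ell)^{n-1}$ points. The balls of radius $3\ell$ about these points are disjoint and lie in $B_{5\Lambda}(z)$. As $g(u)$ is radial, its integral over each of them equals its integral over $B_{3\ell}(x)$. Together with (\ref{ball}), this gives (\ref{packing}) with $d=1$.

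Now define $\ell\in(0,1]$ by
\begin{equation}\label{ell}
\ell^{\,d-\alpha}=C_1\Lambda^d(1+\cG_z).
\end{equation}
Then (\ref{packing}) yields $\int_{B_{3\ell}(x)}g(u)\le\ell^{\,n-\alpha}$ for all $x\in U_z$. Hence Claim 1 applies to
\[
v=\ell^{\frac{2m}{p-1}}u(x+\ell\,\cdot\,,t),\qquad f=\ell^{\frac{2m}{p-1}+2m}u_t(x+\ell\,\cdot\,,t).
\]
Scaling back, we find for $m\le k\le2m-1$
\[
\int_{\Omega\cap B_\ell(x)}|\nabla^ku|^2\lesssim\ell^{-2(k-m)}\int_{B_{3\ell}(x)}\big(g(u)+\ell^{2m}u_t^2\big)
\le\int_{B_{3\ell}(x)}\big(\ell^{2-2m}g(u)+u_t^2\big).
\]
We sum this over a maximal $\ell$-separated set of points $x\in U_z$. The balls $B_\ell(x)$ cover $U_z$, while the balls $B_{3\ell}(x)$ have bounded overlap and lie in $B_{5\Lambda}(z)$. By (\ref{ball}),
\[
\Lambda^{-n}\int_{U_z}H\lesssim\ell^{2-2m}\cG_z+\cD_z .
\]
Finally $\ell^{2-2m}=\big(C_1\Lambda^d(1+\cG_z)\big)^\theta$ by (\ref{ell}). This proves Claim 2.

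\medskip
It remains to use the hypothesis on $\cE_z$ and to integrate in $z$. By (\ref{coercive}) we have $1+\cG_z\lesssim K+\cD_z^q$. Since $q(1+\theta)<1$, it follows that
\[
(1+\cG_z)^{1+\theta}\lesssim K^{1+\theta}+\cD_z .
\]
By (\ref{weight}), $\eta_y(x)\lesssim\Lambda^{-n}\int_{B_\Lambda(x)}\eta_y(z)\,dz$. Fubini's theorem and Claim 2 therefore give
\[
\cF_y\lesssim\Lambda^{-n}\int_{\R^n}\eta_y(z)\Big(\Lambda^{-n}\int_{U_z}H\Big)dz
\lesssim\Lambda^{d\theta}\Big(K^{1+\theta}+\Lambda^{-n}\int_{\R^n}\eta_y(z)\,\cD_z\,dz\Big).
\]
Now $\varphi*\varphi\lesssim\varphi$, because $\varphi$ is integrable and, for any $w'$, one of $|w'|$ and $|w-w'|$ is at least $|w|/2$. Thus
\[
\Lambda^{-n}\int_{\R^n}\eta_y(z)\eta_z(x)\,dz\lesssim\eta_y(x),
\qquad\text{and so}\qquad
\Lambda^{-n}\int_{\R^n}\eta_y(z)\,\cD_z\,dz\lesssim\cD_y .
\]
This proves (\ref{fluxest}). \qed

\section{Proof of Theorem \ref{main}}

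In this section we combine Lemmas \ref{energy} and \ref{flux}. Fix $t_0\in(0,1)$ and $M$ with $|u|\le M$ on $\Omega\times(0,t_0]$. We denote by $c_*$ and $C_*$ positive constants that depend only on $m,n,p,\Omega,t_0$ and $M$.

We begin with the monotonicity inequality.

\begin{lemma}\label{mono}
There is $\Lambda\ge1$, depending only on $m,n,p,\Omega,t_0$ and $M$, with the following property. For all $S\in(t_0,1]$, $y\in\R^n$ and $t\in[t_0,S)$,
\begin{equation}\label{monoineq}
\tau\frac d{dt}\cE_y\le-c_0\big(\cD_y+\cG_y\big)+C_0
\end{equation}
and
\begin{equation}\label{bounded}
|\cE_y|\le C_* .
\end{equation}
Here $c_0,C_0>0$ depend only on $m,n,p$ and $\Omega$.
\end{lemma}

\pf {\it Step} 1. Let $K\ge1$ and put $\cE^*(t)=\sup_{z\in\R^n}\cE_z(t)$. At any time at which $\cE^*\le K$, Lemmas \ref{energy} and \ref{flux} give
\[
\tau\frac d{dt}\cE_y\le-\frac12\cD_y-c\,\cG_y+C+C_2\Lambda^{d\theta-2}\big(K^{1+\theta}+\cD_y\big).
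\]
So (\ref{monoineq}) holds at such a time, with $c_0$ and $C_0$ independent of $K$ and $\Lambda$, provided that
\begin{equation}\label{choice}
C_2\Lambda^{d\theta-2}K^{1+\theta}\le\frac14 .
\end{equation}

\noindent{\it Step} 2. By (P), $|e(u)|\le C_*$ at time $t_0$. Since $\tau\le1$ and $L^{-n}\int\eta_y\lesssim1$, we get $\cE^*(t_0)\le K_0$. The constant $K_0$ depends only on $m,n,p,\Omega,t_0,M$, and in particular {\it not} on $\Lambda$ or $S$. Set
\[
K=2\max\{1,\ K_0,\ C_0/c_0\}.
\]
Then fix $\Lambda$ so large that (\ref{choice}) holds. This is possible because $d\theta<2$.

By (P) and (\ref{identity}), $\frac d{dt}\cE_y$ is bounded on compact subintervals of $[t_0,S)$, uniformly in $y$. Hence $\cE^*$ is continuous. Suppose that $t_1\in(t_0,S)$ is the first time at which $\cE^*=K$. On $[t_0,t_1]$, Step 1 and $\cE_y\le\cG_y$ give
\[
\tau\frac d{dt}\cE_y\le-c_0\cE_y+C_0\qquad\text{for every } y .
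\]
Thus $\cE_y(t_1)\le\max\{K_0,C_0/c_0\}\le K/2$ for every $y$, a contradiction. Therefore $\cE^*<K$ on $[t_0,S)$, and (\ref{monoineq}) holds on this whole interval.

\smallskip
\noindent{\it Step} 3. It remains to bound $\cE_y$ from below. Put $s=-\log\tau$ and $Y(s)=-\cE_y(t)$. Then $\frac d{ds}=\tau\frac d{dt}$, and $Y$ is defined for all $s\ge-\log(S-t_0)$. By (\ref{coercive}) and (\ref{monoineq}),
\[
Y\le C\big(1+\cD_y^q\big),\qquad Y'\ge c_0\cD_y-C_0 .
\]
Consequently there is $C_3$ such that $Y'\ge c\,Y^{1/q}$ whenever $Y\ge C_3$. As $1/q>1$, if $Y$ ever exceeded $C_3$ it would become infinite at a finite value of $s$. This is impossible. So $-C_3\le\cE_y\le K$, which is (\ref{bounded}). \qed

\medskip
Since $S$ is arbitrary in Lemma \ref{mono}, we obtain Morrey bounds at all scales.

\begin{lemma}\label{morrey}
Let $y\in\R^n$, $t_1\ge t_0$ and $r>0$, with $t_1+2r^{2m}\le1$. Then
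\begin{equation}\label{morreyest}
\int_{t_1}^{t_1+r^{2m}}\!\!\int_{B_r(y)}\big(u_t^2+r^{-2m}|u|^{p+1}\big)\le C_*\,r^{\,n-\alpha}.
\end{equation}
\end{lemma}

\pf Take $S=t_1+2r^{2m}$. Divide (\ref{monoineq}) by $\tau$ and integrate over $[t_1,t_1+r^{2m}]$. By (\ref{bounded}),
\[
c_0\int_{t_1}^{t_1+r^{2m}}\big(\cD_y+\cG_y\big)\frac{dt}\tau\le2C_*+C_0\log2 .
\]
On this interval $r^{2m}\le\tau\le2r^{2m}$ and $r\le L\le2\Lambda r$. In particular $\eta_y\ge c$ on $B_r(y)$. The estimate now follows from the definitions of $\cD_y$ and $\cG_y$. \qed

\bigskip
\noindent{\bf Proof of Theorem \ref{main}}: Fix $t\in(0,1)$ and let $N=\sup_{\Omega\times(0,t]}|u|$. It suffices to show that
\begin{equation}\label{goal}
(1-t)N^{p-1}\le C_* .
\end{equation}
We may assume $N>2M+1$. Choose $y\in\Omega$ and $t_1\le t$ with $|u(y,t_1)|\ge N/2$. Then $t_1>t_0$. Define $\ell\le1$, $R>0$ and $v$ by
\[
\ell^{2m}=N^{1-p},\qquad 2R^{2m}=(1-t_1)N^{p-1},\qquad v(x,s)=\frac1N\,u\big(y+\ell x,\ t_1+\ell^{2m}s\big).
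\]
Since $1-t\le1-t_1$, the bound (\ref{goal}) will follow from $R\le C_*$.

The function $v$ solves (\ref{eq}) in an admissible domain. It satisfies $|v|\le1$ for $-t_0<s\le0$, and $|v(0,0)|\ge\frac12$. By (P), the extension of $v(\cdot,0)$ by zero has Lipschitz constant at most $C_*$. Hence
\begin{equation}\label{nondeg}
\|v(\cdot,0)\|_{L^2(B_1)}\ge c_* .
\end{equation}
On the other hand, (\ref{morreyest}) is invariant under (\ref{scaling}). Thus
\begin{equation}\label{morreyv}
\int_0^{r^{2m}}\!\!\int_{B_r}\big(v_s^2+r^{-2m}|v|^{p+1}\big)\le C_*\,r^{\,n-\alpha},\qquad0<r\le R .
\end{equation}

Let $1\le r\le R$. By (\ref{morreyv}) there is $s_1\in(0,r^{2m})$ with
\[
\int_{B_1}|v(\cdot,s_1)|^{p+1}\le C_*r^{\,n-\alpha}.
\]
We estimate $v_s$ by using (\ref{morreyv}) at the larger radius $R$. With (\ref{nondeg}) this gives
\begin{align*}
c_*&\le\|v(\cdot,s_1)\|_{L^2(B_1)}+s_1^{\frac12}\Big(\int_0^{s_1}\!\!\int_{B_1}v_s^2\Big)^{\frac12}\\
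&\le C_*\,r^{-\frac{\alpha-n}{p+1}}+C_*\,r^m R^{-\frac{\alpha-n}2}.
\end{align*}
Because $\alpha>n$, we can fix $r_*\ge1$, depending only on $m,n,p,\Omega,t_0,M$, such that the first term in the last line is at most $c_*/2$ for $r=r_*$. If $R\le r_*$ we are done. Otherwise we take $r=r_*$ and obtain $R^{(\alpha-n)/2}\le2C_*r_*^m/c_*$. In both cases $R\le C_*$. This proves (\ref{goal}), and hence the theorem. \qed

\end{document}
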